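\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,url}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{vojta}{Statement (V)}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomials in two variables and the non-negative integers]{Polynomials in two variables of arbitrary degree \\ and the set of non-negative integers}
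\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lew and Poonen asked whether some $F\in\bQ[x,y]$ satisfies $F(\bZ^2)=\bZ_{\ge0}$. Stanley asked whether $F(\bZ^2)\subseteq\bZ_{\ge0}$ forces $F$ to take only $O(N/\sqrt{\log N})$ values up to $N$. We answer both questions unconditionally in every degree, unless the curves $F=t$ have just one place at infinity or just two conjugate real ones. This covers every $F$ that is bounded below on $\bR^2$. We settle the remaining polynomials assuming a case of Vojta's conjecture, of which proofs have recently been announced. With that input, a polynomial bounded below on $\bZ^2$ is either quadratic in suitable coordinates or takes $O(N^{3/4+\ep})$ values up to $N$. The exponent $3/4$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Lagrange's theorem on four squares and Gau{\ss}'s theorem on three triangular numbers each exhibit a rational polynomial whose values at integer points are exactly the non-negative integers. One variable is plainly too few for this. The case of two variables was raised by Lew \cite{L} in 1981 and again by Poonen \cite{P} in 2009.

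\begin{question}[Lew--Poonen]\label{Q1}
Is $\bZ_{\ge0}$ the image of $\bZ^2$ under some $F\in\bQ[x,y]$?
\end{question}

Stanley \cite{St} proposed a quantitative form. For $\mathfrak B\subseteq\bR$ put $\R_F(\mathfrak B)=F(\bZ^2)\cap\mathfrak B$.

\begin{question}[Stanley]\label{Q2}
If $F\in\bQ[x,y]$ maps $\bZ^2$ into $\bZ_{\ge0}$, must we have
\begin{equation}\label{stanley}
\#\R_F([1,N])\ll\frac N{\sqrt{\log N}}\,?
\end{equation}
\end{question}

By the theorem of Landau and Bernays \cite{Ber}, this is the true order of magnitude for a positive definite quadratic form. Xiao and Yamagishi \cite{XY} answered Question \ref{Q1} negatively in degree $4$, and proved \eqref{stanley} for irreducible quartics. A subsequent preprint of Xiao \cite{X}, which we do not use, treats both questions in degree $6$. These papers argue by cases, according to the common factors of the homogeneous parts of $F$. We know of no comparable result in higher degree.

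We sort polynomials by their fibres instead. Call $F$ \emph{composite} if $F=\mathfrak F\circ G$ with $G\in\bQ[x,y]$, $\mathfrak F\in\bQ[t]$ and $\deg\mathfrak F\ge2$; this includes the constants. If $F$ is not composite, then by Bertini's theorem the curve $F=t$ is absolutely irreducible for all but finitely many $t\in\bQ$. We write $r=r(F)$ for the number of places at infinity, over $\bC$, of this \emph{general fibre}. We call a non-composite $F$ \emph{exceptional} if $r=1$, or if $r=2$ and the two places are Galois conjugate and defined over a real quadratic field. Finally, $F$ is of \emph{quadratic type} if $F=Q(u,v)+c$, where $\bQ[u,v]=\bQ[x,y]$, $c\in\bQ$, and $Q$ is a positive definite rational quadratic form. Such an $F$ satisfies \eqref{stanley} by \cite{Ber}.

\begin{theorem}\label{main}
Let $F\in\bQ[x,y]$ be bounded below on $\bZ^2$ and not exceptional. Then either $F$ is of quadratic type, or there exists $\delta>0$ such that
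$$\#\R_F([-N,N])\ll N^{1-\delta}.$$
\end{theorem}

\begin{corollary}\label{cor}
Let $F\in\bQ[x,y]$ satisfy $F(\bZ^2)\subseteq\bZ_{\ge0}$. Then \eqref{stanley} holds, and so $F(\bZ^2)\ne\bZ_{\ge0}$, in each of the following cases:
\begin{enumerate}
\item $F$ is bounded below on $\bR^2$;
\item the leading form of $F$ is not a constant times a power of a linear form or of an irreducible indefinite quadratic form;
\item $F-t$ is reducible over $\bQ$ for some $t\in\bQ$;
\item $\deg F\le4$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} also covers the polynomial $(x^2-y^3-y)^4-y+C$, which Tao singled out in \cite{P} as hard to analyse. Its fibres are the curves $x^2=y^3+y+h$ with $y=h^4+C-t$, which have two rational places at infinity. On the other hand, $2(y^2-x^3-x)^2-x$ is exceptional.

For exceptional polynomials we need the following case of Vojta's conjecture \cite[Conjecture 3.4.3]{V}. Here $\hgt(P)=\log\max\{1,|P|\}$, where $|P|$ is the supremum norm.

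\begin{vojta}
Let $W$ be a smooth projective variety over $\bQ$ which contains $\bA^s$ as the complement of a normal crossings divisor $D_W$, and let $\ep>0$. Then, for some constant $c$, the points $P\in\bZ^s$ with $h_{K_W+D_W}(P)>\ep\hgt(P)+c$ are not Zariski dense.
\end{vojta}

\begin{theorem}\label{mainV}
Assume \textup{(V)}, and let $F\in\bQ[x,y]$ be bounded below on $\bZ^2$. Then either $F$ is of quadratic type, or for every $\ep>0$ we have
$$\#\R_F([-N,N])\ll N^{3/4+\ep}.$$
In particular, the answer to Question \ref{Q1} is no and the answer to Question \ref{Q2} is yes.
\end{theorem}

The exponent $3/4$ cannot be lowered, since $x^2+y^4$ takes $N^{3/4+o(1)}$ values up to $N$. General proofs of Vojta's conjecture have very recently been announced. See \cite[Theorem 2.2]{A1} for an announced statement which contains (V), and the reference in \cite{A2} to Alp\"oge's announcement of 7 December 2026. Granting these, Theorem \ref{mainV} settles both questions completely. We have not verified those proofs, so we keep (V) as an explicit hypothesis. Without it we do not resolve the exceptional case.

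Our method also gives an unconditional result with no positivity assumption.

\begin{theorem}\label{three}
Let $F\in\bZ[x,y]$ be non-composite with $r(F)\ge3$. Then all but $O(N^{3/4+\ep})$ elements of $\R_F([-N,N])$ belong to a doubly infinite arithmetic progression contained in $F(\bZ^2)$.
\end{theorem}

\subsection{Outline of the proof}
A composite polynomial takes $O(N^{1/2})$ values in $[-N,N]$. From now on $F$ is therefore non-composite, of degree $n$, and scaled to lie in $\bZ[x,y]$.

An \emph{$F$-line} is a curve parametrized by polynomials $x(t),y(t)\in\bQ[t]$ with $F(x(t),y(t))=t$. An integer point is \emph{admissible} if it lies on no $F$-line. Let $R^*(N)$ be the number of values in $[-N,N]$ which $F$ takes at admissible points. If an integer point $P$ lies on an $F$-line, then $F(\bZ^2)$ contains $F(P)+M\bZ$, where $M$ is a common denominator of $x(t)$ and $y(t)$. Hence every integer point is admissible when $F$ is bounded below on $\bZ^2$.

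When $r=2$ we attach to $F$ a positive integer $q$, defined in \eqref{defq}. The work is divided among three propositions.

\begin{proposition}\label{A}
Suppose that $r\ge3$, or that $r=2$, $q\ge2$ and $F$ is not exceptional. Then $R^*(N)\ll N^{3/4+\ep}$.
\end{proposition}

\begin{proposition}\label{B}
Let $F$ be exceptional and bounded below on $\bZ^2$. Then $\deg F\ge6$, and \textup{(V)} implies $R^*(N)\ll N^{3/4+\ep}$.
\end{proposition}

\begin{proposition}\label{C}
Let $F$ be bounded below on $\bZ^2$, with $r=2$ and $q=1$, and neither exceptional nor of quadratic type. Then $R^*(N)\ll N^{1-\delta}$ for some $\delta>0$, and \textup{(V)} implies $R^*(N)\ll N^{3/4+\ep}$.
\end{proposition}

Theorems \ref{main}, \ref{mainV} and \ref{three} follow at once. For Corollary \ref{cor} we check that an exceptional $F$ satisfies none of (1)--(4). Its general fibre has a real place, hence real points, which excludes (1). The zeros of its leading form are the images of the places at infinity, which excludes (2). A proper factor of $F-t$ would be a non-constant unit on the general fibre with the same order at every place at infinity, which excludes (3). Proposition \ref{B} excludes (4).

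In Section \ref{tree} we describe the ways in which a point can tend to infinity by a compact metric tree. This is a finite part of the valuative tree of Favre and Jonsson, and the formalism is theirs \cite{FJ}. In Section \ref{count} we count values near one point of the tree. We use the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB}, in the global form due to Salberger \cite{Sal}. We also use the subspace theorem, in the manner of Corvaja--Zannier and Ru--Vojta \cite{CZ,RV}. In Section \ref{secA} the integrality of intersection numbers shows that these bounds suffice for Proposition \ref{A}. In Section \ref{secB} we apply (V) to a high power of the plane, an idea which goes back to \cite{CHM,McK}. In the case of Proposition \ref{C} the determinant method gives only $N^{1+\ep}$. In Section \ref{secC} we reduce this case to hyperelliptic curves, and adapt the sphere packing argument of Helfgott and Venkatesh \cite{HV}.

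\textit{Conventions and Notations.} The parameter $N$ is large and $\ep>0$ is small. Implied constants may depend on $F$, on $\ep$ and on other fixed data, and need not be effective. Invariant means invariant under the Galois action.

\section{The tree at infinity}\label{tree}

Blow up the base points of the pencil $F=t$ in $\bP^2$ until $F$ becomes a morphism $X\to\bP^1$. The surface $X$ is defined over $\bQ$, and $D=X\setminus\bA^2$ has normal crossings. Over $\bC$, the components $E_i$ of $D$ are smooth rational curves. They form a basis of the unimodular lattice $\operatorname{Pic}X$, and their dual graph is a tree. We root it at the vertex $0$ given by the line at infinity. The Galois group acts on this rooted tree through a finite quotient.

A \emph{boundary divisor} is a real combination $G=\sum g_iE_i$. Let $Z_i$ be the integral boundary divisors with $Z_i\cdot E_j=\delta_{ij}$, so that $g_i=G\cdot Z_i$. The pull-back of the line at infinity is $H=Z_0=\sum b_iE_i$, with all $b_i\ge1$.

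Give the edge $(i,j)$ length $1/(b_ib_j)$ and \emph{multiplicity} $\mu=\gcd(b_i,b_j)$, and let $\Gamma$ be the resulting compact metric tree. Write $\xi\le\xi'$ if $\xi$ lies on the path $[0,\xi']$, and write $\xi\wedge\xi'$ for the last common point of $[0,\xi]$ and $[0,\xi']$. Put $\alpha(\xi)=1-\dist(0,\xi)$. Let $\phi_G$ be the function on $\Gamma$ which is affine on edges and satisfies $\phi_G(i)=g_i/b_i$.

\begin{lemma}\label{green}
The multiplicity of an edge $(i,j)$ with $i<j$ divides $b_l$ for every $l\ge j$. For all vertices $i,j$ and every boundary divisor $G$ we have
\begin{equation}\label{pot}
Z_i\cdot Z_j=b_ib_j\,\alpha(i\wedge j),\qquad\phi_G(\xi)=\sum_l(G\cdot E_l)\,b_l\,\alpha(l\wedge\xi).
\end{equation}
\end{lemma}

\begin{proof}
For an edge $(i,j)$ with $i<j$ we have $b_jZ_i-b_iZ_j=\sum_{l\ge j}b_lE_l$. Indeed, since $H\cdot E_l=0$ for $l\ne0$, both sides have the same intersection number with each component. The first claim follows. Dividing by $b_ib_j$ and inducting from the root gives $\phi_{Z_j}=b_j\alpha(j\wedge\cdot)$, and hence \eqref{pot}.
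\end{proof}

A \emph{model} is a surface obtained from $X$ by repeatedly blowing up Galois orbits of nodes of the boundary. Blowing up $E_i\cap E_j$ inserts a vertex with coefficient $b_i+b_j$ in $H$. This changes neither the metric tree, nor the multiplicities, nor $\phi_G$ when $G$ is pulled back. We call $\xi\in\Gamma$ \emph{rational} if it is a vertex of some model. Rational points are dense, and Lemma \ref{green} holds on every model.

Let $\bar\alpha(\xi,\xi')$ be the average of $\alpha(\sigma\xi\wedge\xi')$ over the Galois group, and put $a(\xi)=\bar\alpha(\xi,\xi)$. Then $a(0)=1$, and $a$ has slope $-1/\rho$ on an edge with $\rho$ conjugates. Slopes are always measured away from the root. If $\xi''$ is the last point of $[0,\xi]$ having a conjugate $\le\xi'$, then
\begin{equation}\label{avg}
\bar\alpha(\xi,\xi')=a(\xi'')\ge a(\xi).
\end{equation}
To see this, we may assume $\xi''\le\xi'$, and then $\sigma\xi\wedge\xi'=\sigma\xi''\wedge\xi''$ for every $\sigma$.

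Let $K=\dv(dx\wedge dy)$ and $\kappa=\phi_{K+D}$. Then $\kappa(0)=-2$, and $\kappa$ has slope $\mu$ on an edge of multiplicity $\mu$. Indeed, blowing up a node does not change $\kappa$. Blowing up a smooth point of the boundary on $E_i$ creates an edge of length $1/b_i^2$ and multiplicity $b_i$, along which $\kappa$ increases by $1/b_i$.

Let $C=\sum c_iE_i\ge0$ be the fibre of $F$ over $\infty$. Put $m_i=C\cdot E_i\ge0$ and $d=\phi_C$. A vertex $l$ is \emph{dicritical} if $m_l>0$; then $F$ is non-constant on $E_l$, so $c_l=0$. The places at infinity of the general fibre are its intersections with $D$. Thus
$$r=\sum_lm_l,\qquad n=\sum_lm_lb_l,\qquad d(\xi)=\sum_lm_lb_l\,\alpha(l\wedge\xi)=\sum_lm_lb_l\,\bar\alpha(\xi,l).$$
Along the path to a dicritical vertex, $d$ decreases strictly to $0$. As $d\ge0$, no dicritical vertex lies above another. Let $\Gamma_F$ be the union of these paths, and let $\xi^*$ be the last point of $[0,\xi]$ in $\Gamma_F$. Then $d(\xi)=d(\xi^*)$. The next fact is standard.

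\begin{lemma}\label{gcd}
The integers $m_l$ have greatest common divisor $1$.
\end{lemma}

\begin{proof}
If $k$ divides them all, then $k$ divides $C=\sum m_lZ_l$. The support of $C$ is a connected tree of spheres, so the preimage of a small disc about $\infty$ is simply connected. There $1/F$ has a holomorphic $k$-th root. This root is an open map which vanishes on $C$, so it takes $k$ distinct values on a nearby fibre. That fibre is connected, so $k=1$.
\end{proof}

In particular, all non-zero $m_l$ equal $1$ if the dicritical vertices form one orbit, or if $r=2$. In the latter case there are two dicritical vertices $l,l'$, and we put
\begin{equation}\label{defq}
q=Z_l\cdot Z_{l'}=b_lb_{l'}\,\alpha(l\wedge l').
\end{equation}
This integer is positive, because $n\alpha(l\wedge l')=d(l\wedge l')>0$. Such an $F$ is exceptional exactly when $l$ and $l'$ are conjugate and both are fixed by complex conjugation.

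We now relate $\Gamma$ to points of the plane. Let $\lambda_G:\bC^2\to\bR$ be an archimedean Weil function of a boundary divisor $G$ on a model. Up to bounded terms it is linear in $G$, with $\lambda_H=\hgt$ and $\lambda_C=\log\max\{1,|F|\}$. For integral $G$ put $\cL(G)=\{g\in\bC[x,y]:\dv g+G\ge0\}$. Each $g\in\cL(G)$ satisfies $\log|g|\le\lambda_G+O(1)$. If $G$ is invariant, then $\cL(G)$ has a basis in $\bZ[x,y]$.

A \emph{chart} is a polydisc $|z_1|,|z_2|<1/2$ whose coordinates extend past the closed unit polydisc, and in which every boundary component that appears is a coordinate axis. Cover $X(\bR)$ by finitely many charts with real centres, and assign each $P\in\bR^2$ to one which contains it. If the axes of this chart are $E_i$ and $E_j$, let $\pi(P)$ be the point of the edge $(i,j)$ with barycentric coordinates proportional to $(-b_i\log|z_1|,-b_j\log|z_2|)$. If only $E_i$ appears, put $\pi(P)=i$, and if no component appears, put $\pi(P)=0$. Then $\pi(P)$ lies in the compact subtree $\Gamma(\bR)$ fixed by complex conjugation. Blow-ups of nodes are monomial in $z_1,z_2$, so for each $G$ on any model
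\begin{equation}\label{trop}
\lambda_G(P)=\phi_G(\pi(P))\hgt(P)+O(1)\qquad(P\in\bR^2).
\end{equation}

\section{Counting near a point of the tree}\label{count}

We say that $\xi\in\Gamma$ is \emph{$\tau$-sparse} if for each $\ep>0$ it has a neighbourhood $\mathcal U$ such that $F$ takes $O(N^{\tau+\ep})$ values in $[-N,N]$ at admissible points $P$ with $\pi(P)\in\mathcal U$. By compactness, if every point of $\Gamma(\bR)$ is $\tau$-sparse, then $R^*(N)\ll N^{\tau+\ep}$. Likewise, if each $\xi\in\Gamma(\bR)$ is $\tau_\xi$-sparse for some $\tau_\xi<1$, then $R^*(N)\ll N^{1-\delta}$ for some $\delta>0$.

\subsection{Curves}
We quote two bounds. Both are uniform in the coefficients of the curve.

\begin{theorem}[Heath-Brown {\cite[Theorem 15]{HB}}]\label{HB}
Let $R\in\bZ[t,u]$ be absolutely irreducible of degree at most $k$, and let $B_1,B_2\ge2$. Let $T$ be the largest value of $B_1^{e_1}B_2^{e_2}$ over the monomials $t^{e_1}u^{e_2}$ of $R$. Then $R$ has $O_{k,\ep}(T^\ep\exp(\log B_1\log B_2/\log T))$ integer zeros with $|t|\le B_1$ and $|u|\le B_2$.
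\end{theorem}

\begin{theorem}[Binyamini--Cluckers--Novikov \cite{BCN}]\label{BCN}
An irreducible plane curve of degree $k$ over $\bQ$ has $O(k^2B^{2/k}(\log B)^{c})$ rational points of height at most $B$, for $B\ge3$. Here $c$ and the implied constant are absolute.
\end{theorem}

\begin{lemma}\label{curve}
Fix $g\in\bZ[x,y]$ and $A,k_0\ge1$. Let $Y$ be an absolutely irreducible plane curve over $\bQ$ of degree at most $k_0$, on which the function $g$ has degree $e\ge1$. Let $I$ be an interval of length $U\ge1$. Then $Y$ has $O(U^{1/e}N^\ep)$ integer points $P$ with $\hgt(P)\le A\log N$ and $g(P)\in I$, uniformly in $Y$ and $I$. If $g=F$, $e=1$ and $Y$ is not an $F$-line, then the number of these points is $O(N^\ep)$.
\end{lemma}

\begin{proof}
We may assume $U\le N^{O(1)}$. For some bounded integer $c$, the functions $g$ and $u=x+cy$ generate $\bQ(Y)$. Their relation $R(g,u)=0$ is absolutely irreducible, of bounded degree, and of degree $e$ in $u$. Translate $g$ and apply Theorem \ref{HB}, noting that $T\ge B_2^e$.

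In the last case $x,y\in\bQ(F)$ on $Y$, and they are not both polynomials in $F$. Say $x=R_1(F)/R_2(F)$, with $R_1,R_2$ coprime in $\bZ[t]$ and $R_2$ non-constant. Unless there are only $O(1)$ points, the linear equations $R_1(F(P))=x(P)R_2(F(P))$ determine $(R_1,R_2)$ up to a scalar. By Cramer's rule their coefficients are then at most $N^{O(1)}$. Since $R_2(F(P))$ divides the resultant of $R_1$ and $R_2$, the divisor bound finishes the proof.
\end{proof}

In particular, \emph{the admissible points on a fixed curve give $O(N^{1/2+\ep})$ values in $[-N,N]$}. Indeed, on a component where $F$ is not constant, $x$ and $y$ are algebraic over $\bQ(F)$. So $|F(P)|\le N$ implies $\hgt(P)\ll\log N$ for integer points $P$.

\subsection{Test divisors}
On some model, let $L$ be an ample invariant boundary $\bQ$-divisor and let $M$ be an effective boundary $\bQ$-divisor. Suppose that $(L-tM)^2>0$ for $0\le t<t_0$. We call
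$$\Theta=\frac{3(L-\beta M)}{2\sqrt{L^2}},\qquad\text{where}\quad\beta=\frac1{L^2}\int_0^{t_0}(L-tM)^2\,dt,$$
a \emph{test divisor}.

\begin{lemma}\label{det}
Let $\Theta$ be a test divisor and let $\eta,A>0$.
\begin{enumerate}
\item The integer points with $\lambda_\Theta(P)\le-\eta\hgt(P)$ lie on a curve.
\item For $B\ge2$, the integer points with $\lambda_\Theta(P)\le\log B$ and $\hgt(P)\le A\log B$ lie on a curve over $\bQ$ of degree $O(B\log B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scaling $L$ and $M$ by the same factor does not change $\Theta$. So we may assume that they are integral and that $\bigoplus_k\cL(kL)$ is generated in degree one. Then $\cL(kL)$ has dimension $s=\frac12k^2L^2+O(k)$. It has a basis $g_1,\dots,g_s\in\bZ[x,y]$ consisting of monomials of degree $k$ in a fixed basis of $\cL(L)$.

By the Hodge index theorem, $(L-tM)\cdot H>0$ for $0\le t<t_0$. Riemann--Roch therefore gives $\dim\cL(kL-iM)\ge\frac12(kL-iM)^2-O(k)$ for $0\le i<t_0k$. Summing over $i$, we see that a basis $\ell_1,\dots,\ell_s$ of $\cL(kL)$ adapted to this filtration satisfies
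\begin{equation}\label{filt}
\ell_\nu\in\cL(kL-i_\nu M),\qquad0\le i_\nu<t_0k,\qquad\sum_\nu i_\nu\ge\beta ks-O(k^2).
\end{equation}

(1) Take the $\ell_\nu$ with algebraic coefficients. By \eqref{filt},
$$\sum_\nu\log|\ell_\nu(P)|\le ks\,\lambda_{L-\beta M}(P)+O(k^2\hgt(P))+O_k(1).$$
Fix a large $k$. All but finitely many of our points then satisfy $\prod_\nu|\ell_\nu(P)|<\max_\nu|g_\nu(P)|^{-\eta'}$ for some $\eta'>0$. The $\ell_\nu$ are independent linear forms in the $g_\nu$. By Schmidt's subspace theorem \cite{Schm}, the vectors $(g_\nu(P))\in\bZ^s$ lie in finitely many hyperplanes.

(2) Divide the points into $O(\log B)$ classes, on each of which $\lambda_M$ varies by at most $1$. Take $k\ge B$ and points $P_1,\dots,P_s$ in one class, and put $\Delta=\det(g_\nu(P_{\nu'}))$.

Cover the complex points of the model by finitely many charts, and write $z^G$ for the monomial equation of $G$ in a chart. For $g\in\cL(kL)$ let $\|g\|^2$ be the sum, over the charts, of the mean of $|gz^{kL}|^2$ on the torus $|z_1|=|z_2|=1$. Then $\|g_\nu\|\le e^{O(k)}$. Choose the $\ell_\nu$ to be orthonormal. Cauchy's estimate, applied to the holomorphic function $\ell_\nu z^{kL-i_\nu M}$, gives $\log|\ell_\nu|\le k\lambda_L-i_\nu\lambda_M+O(k)$. By Hadamard's inequality, the matrix expressing the $g_\nu$ in the $\ell_\nu$ has determinant at most $e^{O(ks)}$ in modulus. Together with \eqref{filt} and $\lambda_M\ll\log B$, this yields
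\begin{equation}\label{upper}
\log|\Delta|\le k\sum_{\nu}\lambda_{L-\beta M}(P_\nu)+O(ks)\le\tfrac23\sqrt{L^2}\,ks\log B+O(ks).
\end{equation}

Next let $p$ be a prime. Suppose that $u$ of the points are congruent modulo $p$, and expand their columns in Taylor series about one of them. In a non-zero term of the resulting expansion of $\Delta$, these columns involve $u$ distinct monomials in two variables. The degrees of such monomials sum to at least $\frac{2\sqrt2}3u^{3/2}-O(u)$, and the term is divisible by that power of $p$. Treating the $p^2$ residue classes simultaneously and using convexity, we get $v_p(\Delta)\ge\frac{2\sqrt2}{3p}s^{3/2}-O(s)$. If $\Delta\ne0$, then summing over $p\le k$ gives
$$\log|\Delta|\ge\tfrac23\sqrt{L^2}\,ks\log k-O(ks).$$
This contradicts \eqref{upper} once $k/B$ exceeds a suitable constant. So all the determinants vanish for some $k\ll B$. Hence a non-zero rational element of $\cL(kL)$, which has degree $O(B)$, vanishes on the whole class.
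\end{proof}

Let $\theta(\xi)$ be the infimum of $\phi_\Theta(\xi)$ over all test divisors.

\begin{lemma}\label{theta}
If $\xi_1\le\xi_2\le\xi$ and $a(\xi_1)\ge0$, then
$$\theta(\xi)\le\sqrt{a(\xi_1)}\qquad\text{and}\qquad\theta(\xi)\le\tfrac32\sqrt{a(\xi_1)}-\sqrt{\dist(\xi_1,\xi_2)}.$$
In particular, $\theta(\xi)<0$ if $a(\xi)<0$.
\end{lemma}

\begin{proof}
By continuity we may assume that $\xi_1,\xi_2$ are vertices $i,j$ of a model and that $a=a(i)>0$. Let $L_i$ be the Galois average of $Z_i/b_i$. Then $\phi_{L_i}=\bar\alpha(i,\cdot)$, so $L_i$ is effective by \eqref{avg}. It meets each boundary component non-negatively, so it is nef. Moreover $L_i^2=\phi_{L_i}(\xi)=a$. Being a limit of ample invariant divisors, $L_i$ may be used in place of $L$ when bounding $\theta$.

The choice $M=L_i$, $t_0=1$ gives $\beta=1/3$ and the first bound. For the second we may assume $\Delta=\dist(i,j)>0$. Take $M=Z_i/b_i-Z_j/b_j$. By \eqref{pot} it is effective, with $L_i\cdot M=0$, $M^2=-\Delta$ and $\phi_M(\xi)=\Delta$. The choice $t_0=\sqrt{a/\Delta}$ gives $\beta=2t_0/3$ and the second bound. For the last claim, take $\xi_2=\xi$ and choose $\xi_1$ with $a(\xi_1)=0$.
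\end{proof}

\begin{proposition}\label{local}
Let $\xi\in\Gamma$ and $d=d(\xi)$.
\begin{enumerate}
\item If $\theta(\xi)<0$, then $\xi$ is $\frac12$-sparse.
\item If $d>0$ and $\theta(\xi)<d/2$, then $\xi$ is $\tau$-sparse for some $\tau<1$.
\item If $d>0$, $\theta(\xi)\le3d/8$, $r\ge3$, and the dicritical vertices form one orbit, then $\xi$ is $\frac34$-sparse.
\item If $d>0$ and $0\le8a(\xi^*)\le d^2$, then $\xi$ is $\frac34$-sparse.
\end{enumerate}
\end{proposition}

\begin{proof}
We consider admissible points $P$ with $|F(P)|\le N$ and $\pi(P)$ close to $\xi$. In case (1) they lie on a fixed curve, by \eqref{trop} and Lemma \ref{det}(1).

Now let $d>0$. By \eqref{trop} we have $\hgt(P)\le A\log N$, with $A$ depending only on $d$. Also, given finitely many boundary divisors $G$, we can shrink the neighbourhood so that
\begin{equation}\label{near}
\lambda_G(P)\le\bigl(\max\{0,\phi_G(\xi)/d\}+\ep\bigr)\log N.
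\end{equation}
Suppose that $\theta(\xi)\le\vartheta d$ with $\vartheta\ge0$. By Lemma \ref{det}(2), the points lie on a curve of degree $k\ll N^{\vartheta+O(\ep)}$. Put $k_0=2A/\ep$, and decompose this curve over $\bQ$. The components of degree above $k_0$, and those which are not absolutely irreducible, contain $O(k^2N^{2\ep})$ of the points in total. This follows from Theorem \ref{BCN} and B\'ezout's theorem. Let $Y$ be one of the at most $k$ other components, and let $e$ be the degree of $F$ on $Y$. By Lemma \ref{curve}, $Y$ contributes $O(N^{1/2+\ep})$ values if $e=2$, and $O(N^{1/3+\ep})$ values otherwise. This proves (2). It also shows that, when $\vartheta\le3/8$, the components with $e\ne2$ contribute $O(N^{3/4+O(\ep)})$ values.

On any model, an equation $u\in\bZ[x,y]$ of $Y$ has divisor $\overline Y-G$, where $G=\sum(\overline Y\cdot E_i)Z_i$ is integral and invariant. We call $G$ the class of $Y$. We have $e=G\cdot C=\sum m_lg_l$. In case (3) this is a multiple of $r$, so $e\ne2$ and we are done.

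In case (4), Lemma \ref{theta} lets us take $\vartheta=1/\sqrt8<3/8$. It remains to treat the components with $e=2$. Choose a model with a vertex $i\le\xi^*$ such that $0<a(i)<d^2/8+\ep$. Curves of degree at most $k_0$ fall into finitely many classes, since $\sum_l(\overline Y\cdot E_l)b_l=\deg Y$. Fix a class $G$ with $G\cdot C=2$, and put $\gamma=L_i\cdot G/d=\phi_G(i)/d\ge0$. The function $\phi_G$ is non-increasing by \eqref{pot}. Thus each fixed $u\in\cL(G)$ satisfies $u(P)\ll N^{\gamma+\ep}$ by \eqref{near}.

We claim that if $\gamma\ge1/4$, then each curve $Y$ of class $G$ contains
\begin{equation}\label{each}
O\bigl(N^{1/(8\gamma)+O(\ep)}\bigr)
\end{equation}
of the points. Take an ample invariant $\bQ$-divisor $L$ close to $L_i$, and a very ample multiple $mL$. A fixed finite subset of $\cL(mL)\cap\bZ[x,y]$ contains, for each $Y$, an element $g$ which as a section vanishes at none of the at most $k_0$ points of $\overline Y$ on the boundary. This $g$ has degree at least $mL\cdot G\ge m(\gamma d-\ep)$ on $Y$. By \eqref{near} we have $g(P)\ll N^{m(d/8+O(\ep))}$. Lemma \ref{curve} now gives \eqref{each}.

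If $\gamma>3/8$, then \eqref{each} is $O(N^{1/3+O(\ep)})$, which suffices. Let $\gamma\le3/8$, and fix one curve $u=0$ of class $G$. Suppose that another has an equation $u'$ which is algebraically independent of $u$. Then the map $(u,u')$ has bounded fibres away from a fixed curve, and there are $O(N^{2\gamma+2\ep})$ points off that curve. Otherwise $u$ is constant on every curve of class $G$, so only $O(N^{\gamma+\ep})$ such curves contain any of the points. They contribute $O(N^{\gamma+1/2+2\ep})$ values if $\gamma\le1/4$, and $O(N^{\gamma+1/(8\gamma)+O(\ep)})$ values if $1/4\le\gamma\le3/8$. All these exponents are at most $3/4+O(\ep)$.
\end{proof}

\section{Proof of Proposition \ref{A}}\label{secA}

We show that every $\xi\in\Gamma(\bR)$ is $\frac34$-sparse. If $a(\xi^*)<0$, then this follows from Lemma \ref{theta} and Proposition \ref{local}(1). So we assume $a(\xi^*)\ge0$, and write $a=a(\xi^*)$ and $d=d(\xi^*)$.

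\subsection{At least two orbits of dicritical vertices}
By Proposition \ref{local}(4), it suffices to prove that $d>0$ and $d^2\ge8a$.

For an edge $(i,j)$ of $\Gamma_F$ with $i<j$, let $S$ be the set of dicritical vertices which are $\ge$ some conjugate of $j$. Let $S'$ be the set of the remaining dicritical vertices, and call the edge \emph{split} if $S'\ne\emptyset$. Let $\zeta$ be a point of a closed split edge with $a(\zeta)\ge0$ and $a(i)>0$. By \eqref{avg},
$$d(\zeta)=Ua(\zeta)+U',\qquad U=\sum_{l\in S}m_lb_l,\qquad U'=\sum_{l\in S'}m_lb_l\,\bar\alpha(j,l),$$
and $\bar\alpha(j,l)\ge a(i)>0$ for $l\in S'$. Hence $d(\zeta)>0$ and $d(\zeta)^2\ge4UU'a(\zeta)$. We claim that $UU'\ge2$.

If $r=2$, then $UU'=q\ge2$. Suppose that $r\ge3$. Let the edge have multiplicity $\mu$ and $\rho$ conjugates, and put $r_1=\sum_Sm_l\ge\rho$ and $r_2=\sum_{S'}m_l$. Lemma \ref{green} gives $U\ge\mu r_1$. For $l\in S'$, the number $b_l\alpha(j\wedge l)$ equals both $Z_l\cdot Z_i/b_i$ and $Z_l\cdot Z_j/b_j$, so it lies in $\mu^{-1}\bZ$. The same holds for the conjugates of $j$. Therefore $b_l\bar\alpha(j,l)\ge1/(\rho\mu)$, and $U'\ge r_2/(\rho\mu)$. Since $S'$ is invariant, we also have $U'=\sum_{S'}m_lb_l\alpha(j\wedge l)\in\mu^{-1}\bZ$, so $U'\ge1/\mu$. It follows that $UU'\ge\max\{r_1,r_2\}\ge2$.

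This deals with $\xi^*$ if it lies on a split edge and is not the lower end of that edge. Otherwise, follow $\Gamma_F$ upwards from $\xi^*$ to the lower end $i$ of the first split edge. Such an edge exists, because there are at least two orbits and so every edge whose upper end is dicritical is split. On $[0,i]$ we have $d(\cdot)=na(\cdot)$ by \eqref{avg}. Also $d(i)>0$, so $a(i)>0$. The case $\zeta=i$ above now gives $d^2/a=n^2a\ge n^2a(i)\ge8$.

\subsection{One orbit, with $r=2$}
As $F$ is not exceptional, complex conjugation exchanges $l$ and $l'$. Hence $\xi^*\le l\wedge l'$. Then $a=\alpha(\xi^*)$ and $d=2b_la>0$, so $d^2/a=4b_l^2a\ge4q\ge8$. Proposition \ref{local}(4) applies.

\subsection{One orbit, with $r\ge3$}
Let $l\ge\xi^*$ be dicritical and put $b=b_l$, so that $n=rb$. On $\Gamma_F$ we have $d(\cdot)=na(\cdot)$. Put $v(\cdot)=n^2a(\cdot)=nd(\cdot)$ there, and write $v=v(\xi^*)$. If $v\ge64/9$, then $\theta(\xi)\le\sqrt a\le3d/8$, and Proposition \ref{local}(3) applies. So assume $v<64/9$.

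Let $j$ be the last vertex of $[0,l]$ with fewer than $r$ conjugates, and let it have $r/k$ of them. Exactly $k\ge2$ dicritical vertices lie above each conjugate of $j$, and they lie in distinct directions from it. For each dicritical $l'$ there is thus a dicritical $l''>j$ with $l''\wedge l'=j\wedge l'$. So $b^2\alpha(j\wedge l')=Z_{l''}\cdot Z_{l'}$ is an integer. It depends only on the conjugate of $j$ below $l'$. Hence $b\,d(j)=\sum_{l'}b^2\alpha(j\wedge l')$ is a positive multiple of $k$, and $v(j)\ge rk$.

Put $v_1=9$ if $r=3$, in which case $k=3$, and put $v_1=8$ if $r\ge4$. Then there is a point $\xi_1\in[j,\xi^*]$ with $v(\xi_1)=v_1$. The function $a(\cdot)$ has slope $-1/r$ on $[j,l]$, so Lemma \ref{theta} gives
$$n\theta(\xi)\le\psi(v):=\tfrac32\sqrt{v_1}-\sqrt{r(v_1-v)}.$$
The function $\psi$ is convex and $\psi(0)<0$. Moreover, $\psi(64/9)$ equals $\frac92-\sqrt{17/3}$ if $r=3$, and is at most $\frac53\sqrt2$ if $r\ge4$. Both numbers are less than $8/3$. Therefore $\psi(v)<3v/8$, that is, $\theta(\xi)<3d/8$. We conclude by Proposition \ref{local}(1) if $d=0$, and by Proposition \ref{local}(3) if $d>0$. \qed

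\section{Proof of Proposition \ref{B}}\label{secB}

The following lemma is the only place where (V) enters.

\begin{lemma}\label{vojta}
Assume \textup{(V)}. Suppose that $\kappa\ge-d/2$ on $\Gamma$, and that $\kappa>0$ wherever $d=0$. Then $R^*(N)\ll N^{3/4+\ep}$.
\end{lemma}

\begin{proof}
By dyadic summation it suffices to consider admissible points with $N/2<|F(P)|\le N$. By compactness, $\kappa+A'd\ge\eta$ on $\Gamma$ for some $A',\eta>0$. At integer points $h_{K+D}=\lambda_{K+D}+O(1)$, so \eqref{trop} gives $h_{K+D}(P)\ge\eta\hgt(P)-O(\log N)$. Apply (V) to $X$. After discarding a fixed curve, we may assume that $\hgt(P)\le A\log N$ for a constant $A$.

Fix a large integer $s$, and let $F_\nu$ denote $F$ on the $\nu$-th factor of $(\bA^2)^s$. By resolution of singularities there is a compactification $W$ of $\bA^{2s}$, as in (V), which dominates $X^s$ and on which each $F_\nu-F_1$ is a morphism to $\bP^1$. Choose continuous metrics on the logarithmic cotangent bundles of $(W,D_W)$, $(X,D)$ and $(\bP^1,\infty)$. Pull-back along a morphism of such pairs is bounded for these metrics. With $\Omega=\bigwedge_\nu dx_\nu\wedge dy_\nu$, we have $h_{K_W+D_W}=-\log\|\Omega\|+O(1)$ at integer points.

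Let $I$ be an interval of length $U=N^{1/2-\ep}$, let $S_I$ be the set of our points with $F(P)\in I$, and take $P_1,\dots,P_s\in S_I$. Since $\kappa\ge-d/2$, at each $P_\nu$ we have
$$\|dx\wedge dy\|\asymp\exp(-\lambda_{K+D})\ll N^{1/2}.$$
The logarithmic form $dF/F$ has non-zero residues along $C$, so it does not vanish near $C$. Thus $\|dF\|\asymp N$ at $P_\nu$. We can therefore write $dx\wedge dy=dF\wedge\omega_\nu$ at $P_\nu$, with $\|\omega_\nu\|\ll N^{-1/2}$. On $(\bP^1,\infty)$ we have $\|dt\|\asymp\max\{1,|t|\}$, so $\|d(F_\nu-F_1)\|\ll U$ at $(P_1,\dots,P_s)$. At this point
$$\Omega=\pm\,dF_1\wedge\bigwedge_{\nu\ge2}d(F_\nu-F_1)\wedge\bigwedge_\nu\omega_\nu,$$
and so $\|\Omega\|\ll NU^{s-1}N^{-s/2}=N^{1/2-(s-1)\ep}$. If $(s-1)\ep\ge2$, then $h_{K_W+D_W}(P_1,\dots,P_s)\ge\log N$.

Apply (V) to $W$, with $1/(2A)$ in place of $\ep$. We obtain a non-zero polynomial $R$, independent of $N$ and $I$, which vanishes on $S_I^s$. Hence $S_I$ lies on a curve over $\bQ$ of degree at most $\deg R$. Otherwise we could show, one factor at a time, that $R$ vanishes identically. By Lemma \ref{curve}, $S_I$ contributes $O(U^{1/2}N^\ep)$ values. Summing over $O(N/U)$ intervals gives $O(N^{3/4+2\ep})$.
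\end{proof}

Now let $F$ be exceptional and bounded below on $\bZ^2$. Suppose that $\bQ[u,v]=\bQ[x,y]$, with $u,v$ scaled to lie in $\bZ[x,y]$. The map $(u,v)$ preserves $F$-lines, and it sends $\bZ^2$ onto a subset of $\bZ^2$ which contains a congruence class. We may therefore pass to coordinates in which $n$ is minimal, retaining the hypothesis that $F$ is bounded below on a congruence class. In particular $n\ge2$, and the leading form of $F$ for any positive weights is non-negative on $\bR^2$.

The places at infinity lie over either one rational point or two conjugate real points of the line at infinity. In the first case we arrange, by a linear substitution, that the leading form is a multiple of $y^n$. Since the places are conjugate, $x$ and $y$ have poles at all of them, with orders in a fixed ratio $w_1:w_2$ in lowest terms. Here $w_1>w_2$ in the first case and $w_1=w_2=1$ in the second. Let $\gamma_1,\dots,\gamma_s$, where $s\in\{1,2\}$, be the distinct values of $y^{w_1}/x^{w_2}$ at the places. They are real and non-zero. Factoring $F-t$ into Puiseux series shows that the leading form of $F$ for the weights $(w_1,w_2)$ is
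$$c\,\Psi^k,\qquad\Psi=\prod_{\nu=1}^s(y^{w_1}-\gamma_\nu x^{w_2}),\qquad n=ksw_1.$$
As $\Psi$ changes sign, $k$ is even. If $s=1$, then $w_2\ge2$, since otherwise $F$ would have smaller degree in the coordinates $(\Psi,y)$. In all cases, therefore,
\begin{equation}\label{weights}
k\ge2\qquad\text{and}\qquad sw_1w_2\ge w_1+w_2.
\end{equation}

\subsection{The bound for $R^*(N)$}
Let $l$ be dicritical. Let $j\le l$ be the vertex whose valuation is the degree for the weights $(w_1,w_2)$. It is the root if $w_1=w_2$. Otherwise $E_j$ arises by blowing up the point at infinity of $y=0$, and then a sequence of nodes. Thus $[0,j]$ is invariant and of multiplicity $1$, and
$$b_j=w_1,\qquad\kappa(j)=-\frac{w_1+w_2}{w_1},\qquad a(j)=\frac{w_2}{w_1}.$$
When $E_j$ is created, the general fibre meets it at $s$ conjugate smooth points of the boundary. So each edge of $[j,l]$ has multiplicity $\mu\ge w_1$ and $\rho\ge s$ conjugates.

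On $[0,l]$ the function $\kappa+d/k=\kappa+sw_1a$ has slope $\mu-sw_1/\rho$. Its minimum is therefore attained at $j$, where it is non-negative by \eqref{weights}. Hence $\kappa\ge-d/2$ on $\Gamma_F$.

Let $(i,l)$ be the last edge of $[0,l]$. Then $a(i)=1/(rb_ib_l)$, while $rb_i^2a(i)\in\bZ$ by \eqref{pot}. So $b_l\mid b_i$, and the slope on this edge is $b_l-sw_1/r=(n-sw_1)/r>0$. It follows that $\kappa(l)>0$. Away from $\Gamma_F$ the function $\kappa$ increases while $d$ stays constant. So Lemma \ref{vojta} applies.

\subsection{The degree}
We do not use (V) here. The minimal degree $n$ is even. If $n<6$, then \eqref{weights} forces $k=s=2$ and $w_1=w_2=1$. Rescale so that $F$ is bounded below on $\bZ^2$. Its leading form is $cQ^2$, where $c>0$ and $Q$ is an irreducible indefinite quadratic form. We argue as in \cite[Section 5]{XY}.

Let $Q'$ be any rational polynomial with leading form $Q$. Along each of the four half-lines on which $Q=0$, there are integer points tending to infinity on which $Q'$ is constant. They are obtained by applying, about the centre of $Q'$, automorphs of $Q$ congruent to the identity modulo a suitable integer.

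Taking $Q'=Q$ shows that $Q$ divides the cubic part of $F$. So $F=cQ'^2+R$ for some such $Q'$, with $\deg R\le2$. Using the points for this $Q'$, we see that the quadratic part $R_2$ of $R$ is non-negative on the two lines $Q=0$. If it is positive on both, then $F$ tends to $+\infty$ on $\bR^2$, and the fibres have no real place at infinity. Otherwise $Q\mid R_2$, so $R=c'Q'+R'$ with $\deg R'\le1$. Since $R'$ is bounded below along all four half-lines, it is constant, and $F$ is composite. Both conclusions contradict our assumptions. \qed

\section{Proof of Proposition \ref{C}}\label{secC}

Let $F$ be as in Proposition \ref{C}. Let $l,l'$ be the dicritical vertices, labelled so that $b=b_l\ge b'=b_{l'}$. Put $j=l\wedge l'$, so that $\alpha(j)=1/(bb')$.

Suppose that $F$ is a quadratic polynomial in some coordinates over $\bQ$. Its quadratic part is then non-degenerate, as $r=2$. It is positive definite, as $F$ is bounded below on a congruence class. Thus $F$ is of quadratic type, which we have excluded. In particular $j\ne0$, since $j=0$ would give $n=b+b'=2$.

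\subsection{A pencil of hyperelliptic curves}
The polynomial $h$ below is in essence an approximate root of $F$ in the sense of Abhyankar and Moh \cite{AM}.

\begin{lemma}\label{root}
We have $b=b'=b_j$, and the only edges going up from $j$ lead to $l$ and $l'$. There exists $h\in\bZ[x,y]$ with $\dv h=\Lambda-Z_j$, where $\Lambda$ is the closure of the curve $h=0$.
\end{lemma}

\begin{proof}
When $E_j$ is created, at most one edge goes up from $j$. Every other direction at $j$ comes from blowing up a smooth point of the boundary, and in such a direction $b_j$ divides all the $b_i$. So $b_j$ divides $b$ or $b'$. As $Z_j\cdot Z_{l'}=b_j/b$ is an integer, we get $b_j=b$. Then $Z_j\cdot Z_i=b_i/b'$ for $i\ge j$, so
\begin{equation}\label{divb}
b'\mid b_i\qquad(i\ge j).
\end{equation}
Put $k=n/b'=1+b/b'$. Then $c_j=k$, and $c_i=k\,Z_{l'}\cdot Z_i>0$ for $i\not\ge j$.

Let $Y=\sum_{i\not\ge j}(c_i/k)E_i$. Let $\mathcal E$ be the total transform of $E_j$ from the stage at which it is created. No base point lies at the node below $j$, so $\mathcal E$ is supported on vertices $\ge j$. The support of $Y$ is a tree of spheres, and near it $\dv F=-k(Y+\mathcal E)$. On a simply connected neighbourhood, a $k$-th root of $F$ is therefore a nowhere vanishing section of $\mathcal O(Y+\mathcal E)$. We have $H^1(X,\mathcal O(\mathcal E))=0$, because $X$ is rational and $\mathcal E$ is the pull-back of a $(-1)$-curve. So the restriction of this section to $Y$ lifts to some $h\in\cL(Y+\mathcal E)$.

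Vanishing nowhere on $Y$ is an open condition and $Y+\mathcal E$ is invariant, so we may take $h\in\bZ[x,y]$. It has degree $n/k=b'<n$, so $F$ is constant on only finitely many curves $h=c$. The constants vanish on $Y$ as sections. After subtracting a constant from $h$, we may thus assume that the curve $h=0$ contains an integer point and that $F$ is not constant on it.

The closure $\Lambda$ of this curve meets only components $E_i$ with $i\ge j$, and $\sum(\Lambda\cdot E_i)b_i=b'$. By \eqref{divb}, $\Lambda$ meets $D$ exactly once, transversally, on a component $E_i$ with $b_i=b'$. So it is irreducible with one place at infinity, and $\dv h=\Lambda-Z_i$. The degree of $F$ on $\Lambda$ is
$$Z_i\cdot C=b'd(i)\le b'd(j)=1+b'/b.$$
If this degree were $1$, then $h=0$ would be an $F$-line through an integer point. Hence $b=b'$ and $d(i)=d(j)$.

By \eqref{divb}, no vertex above $j$ has a smaller coefficient in $H$ than $j$, so $E_j$ was not created at a node. Each edge going up from $j$ therefore comes from a base point, and leads to $l$ or $l'$. Along these edges $d$ decreases strictly, so $i=j$.
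\end{proof}

\begin{lemma}\label{hyper}
There are an odd integer $m\ge3$ and polynomials $g,w\in\bZ[x,y]$, with $g\in\bQ F+\bQ h^2$ and $\bQ[x,y]=\bQ[h,g,w]$, which satisfy an irreducible relation
\begin{equation}\label{rel}
w^2=g^m+\sum_{i<m}R_i(h)g^i,\qquad R_i\in\bZ[h],\quad\deg R_i<2(m-i).
\end{equation}
The right-hand side is squarefree in $g$ for all but finitely many values of $h$.
\end{lemma}

\begin{proof}
We have $h=\infty$ on the components $E_i$ with $i>j$, and $F=\infty$ on all the others. So $(h,F):\bA^2\to\bA^2$ is proper, hence finite and flat, and its degree is $Z_j\cdot C=2$. The elements of trace zero form an invertible module over $\bQ[h,F]$, which is therefore free. Thus
$$\bQ[x,y]=\bQ[h,F]\oplus\bQ[h,F]\,w,\qquad w^2=R(h,F).$$
Every automorphism of $\bC^2$ of finite order is conjugate to a linear one \cite{Kam}. So the fixed scheme $w=0$ of the involution $w\mapsto-w$ is isomorphic to $\bA^1$, and the same is true of the curve $R=0$. Hence $R$ is irreducible and has one place at infinity. Give $h$ and $F$ the weights $1$ and $2$. The leading form of $R$ is then a constant times a power of $h$, or of $F-ch^2$ for some $c\in\bQ$.

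Let $\omega$ denote the order of the pole along $E_j$, so that $\omega(h)=1$ and $\omega(F)=2$. On $E_j$, the only pole of $F/h^2$ is a double pole at $\Lambda\cap E_j$. So $\omega$ extends the weighted degree on $\bC(h,F)$ with residue degree $2$. It is therefore the only extension, and is invariant under the involution.

Put $m=\omega(w)$, so that $R$ has weighted degree $2m$. Suppose that its leading form is $S^2$ with $S\in\bC[h,F]$. Then $\omega(w-S)=\omega(w+S)$ and $\omega(w^2-S^2)<2m$, which gives $\omega(w)<m$, a contradiction. So the leading form is $c'(F-ch^2)^m$ with $m$ odd. If $m=1$, then $\bQ[x,y]=\bQ[h,w]$ and $F$ is quadratic in $h,w$, which is excluded. To obtain \eqref{rel}, take $g=M^2c'(F-ch^2)$ for a suitable integer $M$ and rescale $w$.
\end{proof}

We can now prove the second assertion of Proposition \ref{C}. A general curve $h=c$ has class $Z_j$ and genus $(m-1)/2\ge1$. As $Z_j^2=D\cdot Z_j=1$, adjunction gives $(K+D)\cdot Z_j\ge0$, that is, $\kappa(j)\ge0$. So $\kappa>0$ at every $\xi>j$, and this includes all points where $d=0$. The slopes of $\kappa$ on $[0,j]$ are at most $b$, by Lemma \ref{green}. For $\xi\not\ge j$ we thus have
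$$\kappa(\xi)\ge\kappa(\xi\wedge j)\ge-b\dist(\xi\wedge j,j)\ge-b\,\alpha(\xi\wedge j)=-d(\xi)/2.$$
Hence Lemma \ref{vojta} applies.

For the first assertion we use the following estimate, which is proved in Section \ref{packing}.

\begin{lemma}\label{HVlem}
For each odd $m\ge3$ there exists $\delta>0$ with the following property. Let $B\ge2$, and let $R\in\bZ[x]$ be monic and squarefree of degree $m$, with all its complex roots of modulus at most $B^{1-1/(2m)}$. Then $y^2=R(x)$ has $O_m(B^{1/2-\delta})$ integer solutions with $|x|\le B$.
\end{lemma}

Let $\xi\in\Gamma(\bR)$ with $\xi\ne j$. Then $\xi^*\ne j$ by Lemma \ref{root}. If $a(\xi^*)<0$, then Proposition \ref{local}(1) applies, so assume $a(\xi^*)\ge0$. If $\xi^*<j$, then $a(\xi^*)=\alpha(\xi^*)>b^{-2}$ and $d(\xi)=2b\,a(\xi^*)$. If $\xi^*>j$, then complex conjugation fixes $l$ and $l'$, so they are invariant because $F$ is not exceptional. In this case $a(\xi^*)=\alpha(\xi^*)<b^{-2}$ and $d(\xi)=b\,a(\xi^*)+1/b$. Either way $d(\xi)>2\sqrt{a(\xi^*)}$, and Proposition \ref{local}(2) applies.

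It remains to treat $\xi=j$. If $|F(P)|\le N$ and $\pi(P)$ is close to $j$, then $h(P)\ll N^{1/2+\ep}$ by \eqref{near}. So $|g(P)|\le B=N^{1+3\ep}$. Fix the value $c$ of $h$. The right-hand side of \eqref{rel} has roots of modulus $O((1+|c|)^{2-1/m})$, which is at most $B^{1-1/(2m)}$. Apart from finitely many fixed curves $h=c$, Lemma \ref{HVlem} leaves $O(N^{1/2+\ep}B^{1/2-\delta})$ points. Thus $j$ is $(1-\delta)$-sparse, and Proposition \ref{C} follows.

\subsection{Proof of Lemma \ref{HVlem}}\label{packing}
Helfgott and Venkatesh \cite{HV} obtained a saving of this kind for elliptic curves, from the fact that nearby integer points repel each other in the Mordell--Weil lattice. We do the same in the Jacobian. Let $0<\eta<1/(10m)$ be small and let $B$ be large.

\emph{Step 1: discarding points.} By Theorem \ref{HB}, an arithmetic progression in $[-B,B]$ with $U$ terms contains $O(U^{1/2}B^\ep)$ of the integers $x$ to be counted. So we may discard those with $|x|\le B^{1-\eta}$. The others have $x>0$, and by symmetry we may assume $y>0$. Then $y\gg B^{m(1-\eta)/2}$.

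Let $y_0$ be the largest divisor of $y$ composed of primes dividing $\operatorname{disc}R$. Since $y$ and $|\operatorname{disc}R|$ are at most $B^{O(1)}$, there are $O(B^\ep)$ possibilities for $y_0$. If $p^k\mid R(x)$, then $v_p(x-\vartheta)\ge k/m$ for some root $\vartheta\in\overline{\bQ}_p$ of $R$. So, given $y_0$, the integer $x$ lies in $O(B^\ep)$ classes to a modulus which is at least $y_0^{1/m}$. The points with $y_0>B^{1/10}$ thus number $O(B^{1/2-1/(20m)+3\ep})$, and we discard them too. The remaining points satisfy $y/y_0\gg B^{4/3}$.

Divide them into $O(B^{1/2-\eta})$ \emph{clusters}, in each of which $x$ varies by at most $B^{1/2+\eta}$. It suffices to show that a cluster has $O(B^{\eta/2})$ points.

\emph{Step 2: local heights.} Let $O$ be the point at infinity of the curve, $\iota$ the hyperelliptic involution and $J$ the Jacobian. Identify $P$ with the class of $P-O$, so that $\iota P=-P$. For divisors $A,A'$ of degree zero with disjoint supports, the N\'eron--Tate pairing is $\langle A,A'\rangle=-\sum_v(A,A')_v$; see \cite{Gr,Hr}. Here $(A,A')_p=((\overline A+\Phi_A)\cdot\overline{A'})_p\log p$ on a regular model, where the vertical $\bQ$-divisor $\Phi_A$ makes $\overline A+\Phi_A$ orthogonal to all fibre components. The term $(A,A')_\infty$ is $u_A(A')$, where $u_A$ is harmonic off $A$, with singularity $-k\log|z-z_P|$ at a point $P$ of multiplicity $k$ in $A$.

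The Weierstrass model over $\bZ$ has integral fibres and is smooth along $O$, since $R$ is monic of odd degree. In particular it is normal. Resolve its singularities. For an integer point $P$, take $\Phi_P=\Phi_{P-O}$ supported on the exceptional curves. Their intersection matrix is negative definite, so $\Phi_P$ is effective. For an integer point $Q\ne P$ put $I(P,Q)=\sum_p((\overline P+\Phi_P)\cdot\overline Q)_p\log p\ge0$. The divisor of $x-x_P$ is $\overline P+\Phi_P+\overline{\iota P}+\Phi_{\iota P}-2\overline O$, and $\overline O$ is disjoint from the other terms and from $\overline Q$. Hence
\begin{equation}\label{fin}
I(P,Q)+I(\iota P,Q)=\log|x_P-x_Q|\qquad(x_P\ne x_Q).
\end{equation}
At a prime dividing $y_P/y_0$, the point $P$ has smooth reduction and meets $\iota P$ with multiplicity $v_p(2y_P)$. For our points, therefore,
\begin{equation}\label{self}
I(P,\iota P)\ge\tfrac43\log B-O(1).
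\end{equation}

At the archimedean place, $z=x^{-1/2}$ is a coordinate on a disc $|z|\le\varrho=\frac12B^{-1/2+1/(4m)}$ about $O$, and $\iota$ acts by $z\mapsto-z$. Our points have $0<z_P<\varrho/8$. If $A=P_1-P_2$ is supported in $|z|\le\varrho/8$, then on the disc
\begin{equation}\label{arch}
u_A(z)=-\log\left|\frac{z-z_{P_1}}{z-z_{P_2}}\right|+\text{constant}+O(1).
\end{equation}
Indeed, the difference between $u_A$ and the logarithmic term is harmonic on the disc. Let $o_1$ and $o_2$ be its oscillations on $|z|\le\varrho$ and $|z|\le\varrho/4$. The maximum principle, applied to $u_A$ outside the smaller disc, gives $o_1\le o_2+O(1)$. Harnack's inequality gives $o_2\le co_1$ with an absolute constant $c<1$. So $o_1=O(1)$.

\emph{Step 3: repulsion.} Let $P\ne Q$ lie in one cluster. By \eqref{fin} and \eqref{arch},
$$2\langle P,Q\rangle=\langle P-\iota P,Q-O\rangle\le\log|x_P-x_Q|+\log\frac{|z_P-z_Q|}{z_P+z_Q}+O(1).$$
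The last fraction is at most $|x_P-x_Q|/B^{1-\eta}$. So the right-hand side is at most $3\eta\log B+O(1)$, and $\langle P,Q\rangle\le2\eta\log B$. Next, \eqref{fin}, \eqref{self} and \eqref{arch} give
$$\langle P,P\rangle-\langle P,Q\rangle=-\langle P-O,\iota P-\iota Q\rangle=I(P,\iota P)-I(P,\iota Q)+O(1)\ge\tfrac12\log B.$$
Taking $P$ to be the longer of the two vectors, we see that $\langle P,P\rangle\ge\frac14\log B$ for all but at most one point of the cluster. The angle between any two such points has cosine at most $8\eta$.

By the bound of Kabatiansky and Levenshtein \cite{KL}, the number of unit vectors in $\bR^k$ with pairwise inner products at most $8\eta$ is $O_\eta(\exp(ck\eta^2\log(1/\eta)))$, with $c$ absolute. Finally, $2$-descent \cite{Scha} embeds $J(\bQ)/2J(\bQ)$ in the group of square classes of $\bQ[x]/(R)$ which have even valuation away from $2\operatorname{disc}R$. The fields involved have class number at most $B^{O(1)}$, so $J(\bQ)$ has rank $O_m(\log B)$. Hence a cluster has $O(B^{\eta/2})$ points once $\eta$ is small enough in terms of $m$. \qed

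\end{document}
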